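\documentclass[12pt,reqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm,mathrsfs,mathtools}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theo}{{\sc Theorem}}[section]
\newtheorem{cor}[theo]{{\sc Corollary}}
\newtheorem{lem}[theo]{{\sc Lemma}}
\newtheorem{prop}[theo]{{\sc Proposition}}
\newenvironment{rem}{\medskip\noindent{\it Remark:\/} }{\medskip}
\newcommand{\step}[2]{\par\addvspace{\medskipamount}\noindent\emph{Step #1: #2}\par\nobreak\smallskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Hs}{\mathscr{H}}
\newcommand{\Ns}{\mathscr{N}}
\newcommand{\sg}{\mathfrak{s}}
\newcommand{\jb}[1]{\langle #1\rangle}
\allowdisplaybreaks

\title[Molecules and Long-Range Potentials at One Energy]{On the Determination of Molecules and Long-Range Potentials by Scattering at One Energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

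\begin{abstract}
We prove that in dimension $d\geq 3$, two long-range potentials with the same scattering matrix at one positive energy coincide as soon as their \emph{difference} decays exponentially, or merely at a quasi-analytic rate. The potentials themselves may decay like an arbitrarily small negative power, may have Coulomb singularities, and need no symmetry or analyticity. We deduce that one scattering matrix of the electrostatic potential of a molecule or ion determines the positions and charges of its nuclei and its electron density. In particular, the coincidence between Coulomb and hyperbolic scattering characterizes the point charge. The proof replaces analytic continuation in the complex momentum by a chain of Carleman estimates, along which the imaginary part of the momentum drifts to zero.
\end{abstract}
\maketitle

\section{Introduction}
Let $d\geq 3$ and $\lambda\in\R$. At energy $1$, the scattering matrix of the Coulomb operator $-\Delta-2\lambda/|x|$ multiplies the spherical harmonics of degree $n$ by
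\begin{equation}\label{eq:coulombS}
\frac{\Gamma(n+\frac{d-1}{2}-\lambda i)}{\Gamma(n+\frac{d-1}{2}+\lambda i)}.
\end{equation}
Suitably normalized, the scattering matrix $S_{\mathbb{H}^d}(\lambda)$ of hyperbolic space is the same operator. Lohr \cite{L24} accounted for this by constructing a unitary map that intertwines the two Poisson operators. It is natural to ask the converse question. Can another potential with a Coulomb tail produce \eqref{eq:coulombS}? More generally, how much of a long-range potential does one scattering matrix determine? The singularities of the scattering matrix give the asymptotic expansion of a Coulomb-like potential at infinity \cite{J99}, but they say nothing about what lies beyond all orders of that expansion.

In this article, we recover this remaining part when it is exponentially small, over an arbitrary long-range background. A dilation reduces any positive energy to $1$ and preserves all of our hypotheses, so we work at energy $1$ throughout. We call a potential $V=V^L+V^S$ \emph{admissible} if $V^L$ and $V^S$ are real, $V^L\in C^1(\R^d)$, and
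\begin{equation}\label{eq:adm}
|V^L|+\jb{x}|\nabla V^L|\leq C\jb{x}^{-\delta},\qquad |V^S|\leq C\jb{x}^{-1-\delta}\sg(x),\qquad \sg(x)\coloneqq 1+\sum_{k}\frac{1}{|x-x_k|},
\end{equation}
for some $\delta>0$ and finitely many points $x_k$. Let $B^*$ be the space of $u$ for which $R^{-1}\int_{|x|<R}|u|^2$ is bounded on $R\geq1$, and let $B_0^*$ be the subspace where this quantity tends to $0$. The space of scattering solutions is
\begin{equation*}
\Hs_V\coloneqq\{u\in B^*\mid (-\Delta+V-1)u=0\}.
\end{equation*}
For the Coulomb potential, this is the range of the Poisson operator studied in \cite{L24}. We say that $V_1$ and $V_2$ have \emph{the same scattering data} if
\begin{equation}\label{eq:same}
\text{for every }u_1\in\Hs_{V_1}\text{ there is }u_2\in\Hs_{V_2}\text{ with }u_1-u_2\in B_0^*.
\end{equation}
When $V_1-V_2$ is short-range, this is the equality of the two scattering matrices, written so that no long-range phase has to be chosen (see \S\ref{sec:scat}).

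Finally, a \emph{quasi-analytic rate} is a function $\omega(r)=r\varepsilon(r)$, where $\varepsilon:[0,\infty)\to(0,\infty)$ is nonincreasing and
\begin{equation}\label{eq:rate}
\lim_{r\to\infty}\frac{\varepsilon(2r)}{\varepsilon(r)}=1,\qquad \int_1^\infty\varepsilon(r)\frac{dr}{r}=\infty .
\end{equation}
The main example is $\omega(r)=\gamma r$ with $\gamma>0$ arbitrarily small. Another is $r/\log(e+r)$. Our main theorem is the following.

\begin{theo}\label{th:main}
Let $d\geq3$, let $V_1,V_2$ be admissible, and suppose that
$$V_1(x)-V_2(x)=O(e^{-\omega(|x|)})\quad\text{as }|x|\to\infty$$
for a quasi-analytic rate $\omega$. If $V_1$ and $V_2$ have the same scattering data, then $V_1=V_2$.
\end{theo}

By Green's formula (Lemma \ref{lem:green}), this follows from a completeness theorem for products of scattering solutions, in which the two potentials need not be related at all.

\begin{theo}\label{th:products}
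Let $d\geq 3$, let $V_1,V_2$ be admissible, and let $|W|\leq C\sg(x)e^{-\omega(|x|)}$ for a quasi-analytic rate $\omega$. If
\begin{equation}\label{eq:orth}
\int_{\R^d}Wu_1u_2\,dx=0\quad\text{for all }u_1\in\Hs_{V_1},\ u_2\in\Hs_{V_2},
\end{equation}
then $W=0$.
\end{theo}

\begin{rem}
The divergence of the integral in \eqref{eq:rate} cannot be dropped from Theorem \ref{th:products}. If the integral converges, Ingham's theorem \cite{I34} gives a nonzero $W=O(e^{-\omega(|x|)})$ with compactly supported Fourier transform. After a modulation, $\widehat W$ vanishes on $|\xi|\leq2$, and then \eqref{eq:orth} holds with $V_1=V_2=0$.
\end{rem}

The first corollary says that the Coulomb--hyperbolic correspondence is rigid.

\begin{cor}\label{cor:rigid}
If $V$ is admissible, $V=-2\lambda/|x|+O(e^{-\omega(|x|)})$ at infinity for a quasi-analytic rate $\omega$, and the scattering matrix of $V$ is $S_{\mathbb{H}^d}(\lambda)$, then $V=-2\lambda/|x|$.
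\end{cor}

This is Theorem \ref{th:main} with $V_2=-2\lambda/|x|$. The second corollary requires no knowledge of the background.

\begin{cor}\label{cor:gevrey}
The scattering matrix at one energy is injective on the class of real, smooth classical symbols $V\sim\sum_{k\geq1}v_k(x/|x|)|x|^{-k}$ with $v_1$ constant for which, with $C=C(V)$,
$$\Big|V(x)-\sum_{k<n}v_k(x/|x|)|x|^{-k}\Big|\leq C^{n+1}n!\,|x|^{-n}\qquad\text{for all }n\geq1,\ |x|\geq1 .$$
\end{cor}

Indeed, the scattering matrix of such a symbol determines every $v_k$ when $d\geq3$, by Joshi's theorem \cite{J99}. Optimizing in $n$ shows that two potentials of this class with the same $v_k$ differ by an exponentially small function.

\subsection{Molecular Potentials}
Let $d=3$ and fix a quasi-analytic rate $\omega$. By a \emph{molecule} we mean a real measure $\nu$ of the following form, with finitely many point charges. Its potential is $V_\nu$:
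\begin{equation*}
\nu=\sum_k Z_k\delta_{x_k}+\varrho(x)\,dx,\quad |\varrho(x)|\leq Ce^{-\omega(|x|)},\qquad V_\nu(x)\coloneqq\int\frac{d\nu(y)}{|x-y|}.
\end{equation*}
We assume neither neutrality nor any symmetry or sign condition. The electron density of a bound state below the ionization threshold is bounded and decays exponentially, so the static potentials of atoms, ions and molecules are all of this form.

\begin{theo}\label{th:molecule}
If $\nu_1,\nu_2$ are molecules and $V_{\nu_1},V_{\nu_2}$ have the same scattering matrix at one positive energy, then $\nu_1=\nu_2$.
\end{theo}

In particular, the only molecule with scattering matrix $S_{\mathbb{H}^3}(\lambda)$ is $-2\lambda\delta_0$.

\subsection{Prior Work}
Some restriction on $V_1-V_2$ is needed in any fixed-energy uniqueness theorem. Regge, Newton and Sabatier found transparent potentials on $\R^3$ that decay like $|x|^{-3/2}$, and Grinevich and Novikov \cite{GN95} found transparent Schwartz potentials on $\R^2$ (see the survey \cite{GN24}).

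For compactly supported potentials and $d\geq3$, uniqueness rests on Faddeev's exponentially growing solutions and on the work of Sylvester and Uhlmann \cite{SU87}. Novikov \cite{N94} proved uniqueness when \emph{both} potentials decay exponentially. Eskin and Ralston \cite{ER95}, who also allowed magnetic fields, and Uhlmann and Vasy \cite{UV02} gave other proofs. These arguments pass from real to large complex momenta by analytic continuation. The analyticity comes from the exponential decay of each potential, and so it is not available over a general slowly decaying background.

A second line of work recovers asymptotic expansions at infinity from the singularities of the scattering matrix \cite{JS98,J99,WY05,WY07}. Weder and Yafaev \cite{WY05} and Weder \cite{W07} obtained full uniqueness for short-range potentials that are finite or convergent sums of homogeneous terms outside a ball. In that situation the expansion forces $V_1-V_2$ to have compact support. For radial potentials there are further results based on complex angular momenta, see \cite{DN16}. A general molecular potential lies outside all of these classes, since it has a Coulomb tail and a multipole series that is only asymptotic.

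\subsection{Current Work}
To our knowledge, Theorems \ref{th:main}, \ref{th:products} and \ref{th:molecule} are new already for $\omega(r)=\gamma r$.

Write $x=(x',t)\in\R^{d-1}\times\R$. We construct solutions that behave like $e^{\sigma t}$, with $\sigma$ large, on a large ball, but grow only subexponentially at infinity. The slope $\sigma$ is lowered by a small multiple of $\varepsilon(r)$ at each of a geometric sequence of scales $r$, and \eqref{eq:rate} brings it to zero in finitely many steps. For the second potential we do the same with $e^{-\sigma t}$. The two exponentials then cancel in the product, up to a factor that $W$ absorbs. Two difficulties arise. For small slopes the Carleman weights must be anisotropic (Lemma \ref{lem:tilted}). For intermediate slopes the potential is not a perturbation near the origin, which is the source of Faddeev's exceptional points. We avoid these by solving only in exterior domains and feeding the errors back into the first scale.

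Several ingredients are standard. Step 1 of the proof adapts the density argument of \cite{UV02}, with weights in the manner of Froese and Herbst \cite{FH82}. Step 2 and the final limit follow \cite{SU87}, with the weight convexified as in \cite{KSU07}. The drift of the slope is modeled on proofs of the Denjoy--Carleman theorem by repeated re-expansion. Proposition \ref{prop:multipole} is a version of the theorem of \cite{J99} for singular potentials, and we prove it directly in the appendix.

\subsection{Future Work}
We do not treat $d=2$, magnetic fields, or data known only on an open set of directions. Our use of $d\geq3$ is essential in the last paragraph of \S\ref{sec:proof}. It would also be interesting to extend Theorem \ref{th:molecule} beyond the static potential, to include exchange and polarization.

\section{Background}
Throughout, $P\coloneqq-\Delta+V-1$ and $P^L\coloneqq-\Delta+V^L-1$ with $V$ admissible. We write $\|\cdot\|$ for the $L^2$ norm, and $\|u\|_s\coloneqq\|\jb{x}^su\|$ for the norm of $L^2_s$. By Hardy's inequality, multiplication by $\sg$ maps $H^1\to L^2$ and $L^2\to H^{-1}$. Hence $u,Pu\in L^2_{\rm loc}$ implies $u\in H^2_{\rm loc}$, and uniformly in $x$,
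\begin{equation}\label{eq:elliptic}
\|\sg u\|_{L^2(B(x,1))}+\|\nabla u\|_{L^2(B(x,1))}\leq C\big(\|u\|_{L^2(B(x,2))}+\|Pu\|_{L^2(B(x,2))}\big).
\end{equation}
Iterating the first condition in \eqref{eq:rate} shows that for each $p\in(0,1)$,
\begin{equation}\label{eq:potter}
\omega(s)\geq\tfrac12(s/r)^p\omega(r)\qquad\text{whenever }s\geq r\text{ and }r\text{ is large}.
\end{equation}
In particular, $\omega(r)/r^p\to\infty$ for every $p<1$.

\subsection{Stationary scattering theory}\label{sec:scat}
The operator $-\Delta+V$ has no positive eigenvalues \cite[Theorem XIII.58]{RS78}. We use two facts from \cite[\S30.2]{H85}.
\begin{itemize}
\item[(S1)] The limits $R_\pm\coloneqq(P\mp i0)^{-1}$ exist and are bounded from $L^2_s$ to $B^*\subset L^2_{-s}$ for $s>\frac12$. They satisfy $PR_\pm f=f$ and, since $V$ is real, $\int gR_\pm f=\int fR_\pm g$.
\item[(S2)] If $f\in L^2_s$ for all $s$ and $R_+f=R_-f$, then $R_+f\in L^2_s$ for all $s$.
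\end{itemize}
If $V^L=-2\lambda/|x|$ for large $|x|$, put $\Phi\coloneqq r+\lambda\log(2r)-\frac{\pi}{4}(d-1)$, where $x=r\theta$. The scattering matrix $S_V$ is then defined by the following fact (see \cite{GY99}; the local singularities are added by the resolvent identity).
\begin{itemize}
\item[(S3)] There is a Banach space isomorphism $L^2(\Sph^{d-1})\to\Hs_V$, $g\mapsto u$, such that
$$u-r^{-\frac{d-1}{2}}\big(e^{-i\Phi}g(-\theta)+e^{i\Phi}(S_Vg)(\theta)\big)\in B_0^*.$$
For $f\in L^2_s$ with $s>\frac12$, one has $R_+f-r^{-\frac{d-1}{2}}e^{i\Phi}h(\theta)\in B_0^*$ with $\|h\|\leq C\|f\|_s$.
\end{itemize}
The same description holds for other sufficiently smooth $V^L$, with $\Phi$ a solution of the eikonal equation \cite{GY99}. Two potentials with a short-range difference share the phase $\Phi$, and $S_{V_1}=S_{V_2}$ is then equivalent to \eqref{eq:same}. The proofs of Theorems \ref{th:main} and \ref{th:products} use only (S1) and (S2).

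\begin{lem}\label{lem:green}
Let $V_1,V_2$ be admissible with the same scattering data, and suppose that $W\coloneqq V_1-V_2$ satisfies $|W|\leq C\jb{x}^{-2}\sg$. Then \eqref{eq:orth} holds.
\end{lem}
\begin{proof}
Given $u_1\in\Hs_{V_1}$, \eqref{eq:same} provides $v\in B_0^*$ with $(-\Delta+V_2-1)v=Wu_1$. Let $\chi_R=\chi(\cdot/R)$, where $\chi\in C_c^\infty$ equals $1$ near $0$. For $u_2\in\Hs_{V_2}$,
$$\int\chi_RWu_1u_2=\int v\,[-\Delta,\chi_R]u_2=R^{-1}\,o(R^{1/2})\,O(R^{1/2})$$
by \eqref{eq:elliptic}. Let $R\to\infty$.
\end{proof}

\subsection{Carleman estimates and solvability}
Let $\psi$ and $b$ be smooth real functions on an open set $\Omega$. Let $u\in C_c^\infty(\Omega)$ and $v\coloneqq e^\psi u$. Then $e^\psi P^Lu=L_+v+L_-v$, where
$$L_+\coloneqq-\Delta-|\nabla\psi|^2+V^L-1,\qquad L_-\coloneqq2\nabla\psi\cdot\nabla+\Delta\psi .$$
Writing $\psi''$ for the Hessian, integration by parts gives
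\begin{align*}
2\Re(L_+v,L_-v)&=\int4\psi''(\nabla v,\nabla\bar v)+\big(4\psi''(\nabla\psi,\nabla\psi)-2\nabla\psi\cdot\nabla V^L-\Delta^2\psi\big)|v|^2,\\
\Re(L_+v,bv)&=\int b|\nabla v|^2-\big(b(1+|\nabla\psi|^2-V^L)+\tfrac12\Delta b\big)|v|^2 .
\end{align*}
Since $\|L_+v\|^2\geq-\Re(L_+v,bv)-\frac14\|bv\|^2$, we obtain
\begin{equation}\label{eq:comm}
\begin{aligned}
\|e^\psi P^Lu\|^2\geq\|L_-v\|^2&+\int\big(4\psi''(\nabla v,\nabla\bar v)-b|\nabla v|^2\big)\\
&+\int\big(b(1+|\nabla\psi|^2)+4\psi''(\nabla\psi,\nabla\psi)-\mathcal{E}\big)|v|^2,
\end{aligned}
\end{equation}
where
$$\mathcal{E}\coloneqq bV^L+2\nabla\psi\cdot\nabla V^L+\Delta^2\psi-\tfrac12\Delta b+\tfrac14b^2 .$$

We also recall the usual duality argument. Suppose that $\|me^\psi u\|\leq\|e^\psi Pu\|$ on $C_c^\infty(\Omega)$, for a function $m>0$. Apply the Riesz representation theorem to the functional $e^\psi Pu\mapsto\int fu$ on the closure of $e^\psi PC_c^\infty(\Omega)$. This yields a \emph{linear} map $G$ with
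\begin{equation}\label{eq:duality}
PGf=f\ \text{ in }\Omega,\qquad\|e^{-\psi}Gf\|_{L^2(\Omega)}\leq\|m^{-1}e^{-\psi}f\|_{L^2(\Omega)}.
\end{equation}

\section{Proof of Theorems \ref{th:main} and \ref{th:products}}\label{sec:proof}
By Lemma \ref{lem:green}, it suffices to prove Theorem \ref{th:products}. There are five steps. The first extends \eqref{eq:orth} to solutions of subexponential growth, and the second constructs solutions of size $e^{\sigma t}$. The third and fourth deform the latter into the former, and the fifth passes to the limit.

We may assume that $\delta\leq\frac12$, and that $\delta$ and $\sg$ are common to $V_1$, $V_2$ and $W$. Set
$$a\coloneqq1-\delta\in[\tfrac12,1).$$
For $\sigma>0$, define
$$\kappa\coloneqq\sqrt{1+\sigma^2},\qquad\eta\coloneqq\sigma/\kappa,\qquad D_\sigma(x',t)\coloneqq(\eta x',t).$$
We begin with two Carleman estimates. It is essential that the constants in the first do not depend on $\sigma$.

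\begin{lem}\label{lem:tilted}
There are $c,C>0$, depending only on $d$ and $a$, with the following property. Let $\sigma,r>0$ and $1\leq N\leq c\sigma r$, and put
$$y\coloneqq D_\sigma x/r,\qquad\psi\coloneqq\sigma t+N\jb{y}^a,\qquad\mu\coloneqq aNr^{-2}\jb{y}^{a-2}.$$
If $|V^L|\leq c\kappa^2$ and $|\nabla V^L|\leq c\sigma\mu$ on $\Omega$, then for $u\in C_c^\infty(\Omega)$ and $v=e^\psi u$,
$$\int\mu\big(\sigma^2|v|^2+\eta^2|\nabla v|^2\big)\leq C\|e^\psi P^Lu\|^2 .$$
\end{lem}
\begin{proof}
Implicit constants depend only on $d$ and $a$. The hypotheses give $r^{-1}\leq c\sigma$ and $\mu\leq c^2\sigma^2$. With $z=(z',z_t)\coloneqq y/\jb{y}$, so that $|z|<1$, we have
$$\nabla\psi=(0,\sigma)+D_\sigma e,\quad|e|\leq N/r\leq c\sigma,\qquad\psi''(\xi,\bar\xi)=\mu\big(|D_\sigma\xi|^2-(2-a)|z\cdot D_\sigma\xi|^2\big).$$
We apply \eqref{eq:comm} with
$$b\coloneqq4\mu\eta^2\big(1-(2-a)|z'|^2-\tfrac a2\big).$$
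Since $|z\cdot D_\sigma\xi|^2\leq(|z'|^2+\frac a8)\eta^2|\xi'|^2+C|\xi_t|^2$ and $|\xi'|^2=|\xi|^2-|\xi_t|^2$,
$$4\psi''(\nabla v,\nabla\bar v)-b|\nabla v|^2\geq a\mu\eta^2|\nabla v|^2-C\mu|\partial_tv|^2 .$$
The definition of $L_-$ gives $\sigma|\partial_tv|\leq C(|L_-v|+c\sigma\eta|\nabla v|+\mu|v|)$. Therefore
$$\mu|\partial_tv|^2\leq Cc^2\big(|L_-v|^2+\mu\eta^2|\nabla v|^2+\mu\sigma^2|v|^2\big).$$
Next, $1+|\nabla\psi|^2=\kappa^2+O(c\sigma^2)$ and $\eta\kappa=\sigma$, so
\begin{align*}
b(1+|\nabla\psi|^2)+4\psi''(\nabla\psi,\nabla\psi)&=4\mu\sigma^2\big(2-(2-a)(|z'|^2+z_t^2)-\tfrac a2+O(c)\big)\\
&\geq(2a-Cc)\mu\sigma^2 .
\end{align*}
Finally, $|b|\leq C\mu\eta^2$ and $|\Delta^2\psi|+|\Delta b|\leq C\mu r^{-2}$. Together with the hypotheses on $V^L$, this gives $|\mathcal{E}|\leq Cc\mu\sigma^2$. The lemma follows from \eqref{eq:comm} when $c$ is small.
\end{proof}

\begin{lem}\label{lem:radial}
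For each $A\geq1$ there are $c,C,\rho_*>0$, depending only on $A$, $d$ and $V$, with the following property. Let $\rho\geq\rho_*$, and let $F\in C^\infty((\rho,\infty))$ satisfy
$$(cs)^{-1}\leq F'(s)\leq c,\qquad|F^{(k)}(s)|\leq As^{1-k}F'(s)\quad(k=2,3,4).$$
Then, with $\psi\coloneqq F(|x|)$ and $\mu\coloneqq F'(|x|)/|x|$,
$$\|\mu^{1/2}e^\psi u\|\leq C\|e^\psi Pu\|,\qquad u\in C_c^\infty(\{|x|>\rho\}).$$
\end{lem}
\begin{proof}
Write $s=|x|$ and take $b=4\mu$ in \eqref{eq:comm}. Since $L_-v=2F'\partial_sv+O(\mu)v$,
$$4\psi''(\nabla v,\nabla\bar v)-b|\nabla v|^2=4(F''-\mu)|\partial_sv|^2\geq-Cc|L_-v|^2-Cs^{-2}\mu|v|^2 .$$
Also $b(1+|\nabla\psi|^2)+4\psi''(\nabla\psi,\nabla\psi)\geq(4-Cc^2)\mu$ and $|\mathcal{E}|\leq Cs^{-\delta}\mu$. For small $c$ and large $\rho_*$, this proves the estimate for $P^L$. As $\mu\geq s^{-2}$, we have $|V^S|^2\leq Cs^{-2\delta}\mu$ for large $s$, so $V^S$ can be absorbed.
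\end{proof}

\step{1}{\eqref{eq:orth} holds for solutions of subexponential growth.}
Let $\Ns_V$ be the space of solutions of $Pu=0$ such that $e^{-\jb{x}^p}u\in L^2$ for \emph{some} $p\in(0,1)$. Call $f$ \emph{rapid} if $e^{\jb{x}^p}f\in L^2$ for \emph{every} $p\in(0,1)$. We claim that a rapid $f$ which annihilates $\Hs_V$ also annihilates $\Ns_V$.

For $g\in C_c^\infty$ we have $(R_+-R_-)g\in\Hs_V$, so (S1) gives $R_+f=R_-f$. By (S2), $v\coloneqq R_+f$ lies in every $L^2_s$, and by ellipticity so do its first two derivatives. Fix $p\in(0,1)$. For large $L$, the functions
$$F_L(s)\coloneqq L\log(1+s^p/L)$$
satisfy the hypotheses of Lemma \ref{lem:radial} with $A$ and $\rho$ independent of $L$. Let $\beta$ be smooth, zero near $\{|x|\leq\rho\}$ and one near infinity. Since $e^{F_L}$ grows polynomially, the lemma applies to $\beta v$ by approximation. Letting $L\to\infty$, we find that $\jb{x}^{-1}e^{|x|^p}\beta v\in L^2$. As $p$ was arbitrary, $v$ is rapid. For $u\in\Ns_V$ we can now integrate by parts, using \eqref{eq:elliptic}, to get $\int fu=\int vPu=0$. This proves the claim.

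By \eqref{eq:elliptic} and \eqref{eq:potter}, $Wu$ is rapid for every $u\in\Ns_{V_1}\cup\Ns_{V_2}$. Apply the claim first to $Wu_2$ with $u_2\in\Hs_{V_2}$, and then to $Wu_1$ with $u_1\in\Ns_{V_1}$. We obtain
\begin{equation}\label{eq:orth2}
\int Wu_1u_2=0\qquad\text{for all }u_1\in\Ns_{V_1},\ u_2\in\Ns_{V_2}.
\end{equation}

In Steps 2--4, $V$ denotes either $V_1(x',t)$ or $V_2(x',-t)$, and all constants are chosen to work for both.

\step{2}{Exponentially growing solutions.}
For $\Lambda\geq1$, let
$$\psi_0\coloneqq\sigma t+q_0,\qquad q_0\coloneqq\Lambda\jb{D_\sigma x}^a .$$
This is the weight of Lemma \ref{lem:tilted} with $r=1$ and $N=\Lambda$. Here $\mu\geq a\Lambda\jb{x}^{-1-\delta}$, so the lemma applies with $\Omega=\R^d$ once $\sigma$ is large. For $\sigma\geq1$ we have $\eta^2\geq\frac12$, and Hardy's inequality gives
$$\|V^Sv\|^2\leq C\int\jb{x}^{-1-\delta}\big(|v|^2+|\nabla v|^2\big)\leq\frac{C}{\Lambda}\int\mu\big(\sigma^2|v|^2+\eta^2|\nabla v|^2\big).$$
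We fix $\Lambda$ so large that this term is absorbed. By \eqref{eq:duality}, for all large $\sigma$ there is a linear right inverse $G_0$ of $P$ on $\R^d$ with
\begin{equation}\label{eq:G0}
\|e^{-\psi_0}G_0f\|\leq C\sigma^{-1}\|\jb{x}e^{-\psi_0}f\| .
\end{equation}
For $\theta\in\Sph^{d-2}$, the function $e^{\sigma t+i\kappa\theta\cdot x'}$ is annihilated by $-\Delta-1$. Hence
\begin{equation}\label{eq:cgo}
w\coloneqq e^{\sigma t+i\kappa\theta\cdot x'}-G_0\big(Ve^{\sigma t+i\kappa\theta\cdot x'}\big)\eqqcolon e^{\sigma t}\big(e^{i\kappa\theta\cdot x'}+\mathsf{r}\big)
\end{equation}
satisfies $Pw=0$, $e^{-\psi_0}w\in L^2$, and $\|e^{-\Lambda\jb{x}^a}\mathsf r\|\leq C/\sigma$. The remainder solves
$$(-\Delta-2\sigma\partial_t-\kappa^2+V)\mathsf r=-Ve^{i\kappa\theta\cdot x'}.$$
Multiply by $\chi^2\bar{\mathsf r}$, with $\chi\in C_c^\infty$ real, and take real parts. Using $\int|V||\chi\mathsf r|^2\leq C\|\chi\mathsf r\|\|\chi\mathsf r\|_{H^1}$, we find that $\|\chi\mathsf r\|_{H^1}$ is bounded as $\sigma\to\infty$. Thus $\int\sg|\chi\mathsf r|^2=O(1/\sigma)$, and uniformly in $\theta$,
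\begin{equation}\label{eq:remainder}
\int|W||\mathsf r|^2=O(1/\sigma).
\end{equation}

\step{3}{A chain of weights.}
Fix $c_0\in(0,1)$ no larger than the constant $c$ of Lemma \ref{lem:tilted}, and no larger than the constant $c$ of Lemma \ref{lem:radial} for the functions $F(s)=N\jb{s/r}^a$. (For these functions $A$ depends only on $a$.) Choose $K\geq2$ with $(384K)^a\leq K/2$, and set
$$M\coloneqq128K,\qquad C_0\coloneqq5M/c_0,\qquad\gamma\coloneqq\delta/8 .$$
Choose $\tau>0$ with $32C_0\tau\leq1$ and $C_0\tau\varepsilon(0)\leq c_0$.

We now fix a value $\sigma\geq4$ allowed in Step 2, and introduce a parameter $R$. Until the end of Step 4, $R$ is assumed large depending on $\sigma$. Constants may depend on $\sigma$, but not on $R$ or on the index $j$. Define
$$r_j\coloneqq K^jR,\qquad N_j\coloneqq\tau\omega(r_j),\qquad\sigma_0=\sigma_1\coloneqq\sigma,\qquad\sigma_{j+1}\coloneqq\sigma_j-\frac{N_j}{4Mr_j}\quad(j\geq1).$$
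The numbers $N_j/r_j=\tau\varepsilon(r_j)$ are nonincreasing, and their sum diverges by \eqref{eq:rate}. So there is a first index $J\geq1$ with
$$\sigma_J<\frac{2N_J}{c_0r_J},$$
and $J\geq2$ because $\sigma\geq4$. This is the only use of the divergence in \eqref{eq:rate}. We stop the recursion at $J$, and define the last terms instead by
$$\sigma_{J+1}\coloneqq0,\qquad r_{J+1}\coloneqq r_J,\qquad N_{J+1}\coloneqq C_0N_J .$$
For $j<J$ we have $\sigma_{j+1}\geq\sigma_j/2$ and, by \eqref{eq:rate}, $N_{j+1}\geq KN_j/2$. Moreover,
\begin{equation}\label{eq:sizes}
r_j^{1-\gamma}\leq N_j\leq c_0r_j\quad(1\leq j\leq J+1),\qquad\sigma_j\geq\frac{N_j}{c_0r_j}\geq r_j^{-\gamma}\quad(1\leq j\leq J).
\end{equation}
Put $y_j\coloneqq D_{\sigma_j}x/r_j$ for $0\leq j\leq J$, and $y_{J+1}\coloneqq x/r_{J+1}$. For $1\leq j\leq J+1$, let
$$\psi_j\coloneqq\sigma_jt+q_j,\qquad q_j\coloneqq N_j\big(\jb{y_j}^a-4\big),\qquad\rho_j\coloneqq r_j^{1-2\gamma},\qquad\Omega_j\coloneqq\{|x|>\rho_j\}.$$

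\begin{lem}\label{lem:chain}
For large $R$, the following hold.
\begin{itemize}
\item[(i)] If $0\leq i<j\leq J+1$ and $|y_i|\leq2M$, then $(\sigma_i-\sigma_j)|t|\leq N_j$.
\item[(ii)] If $0\leq j\leq J$ and $M\leq|y_j|\leq2M$, then $\psi_{j+1}-\psi_j\geq2N_{j+1}$.
\item[(iii)] If $1\leq j\leq J+1$, then $q_j\leq\frac18\omega(|x|)-2N_j$ on $\R^d$.
\item[(iv)] If $1\leq j\leq J+1$, there is a linear right inverse $G_j$ of $P$ on $\Omega_j$ with
$$\|e^{-\psi_j}G_jf\|_{L^2(\Omega_j)}\leq C\|(r_j+|x|)e^{-\psi_j}f\|_{L^2(\Omega_j)} .$$
\end{itemize}
\end{lem}
\begin{proof}
(i) We have $|t|\leq2Mr_i$. If $j\leq J$, then
$$\sigma_i-\sigma_j\leq\frac{N_j}{4Mr_i}\sum_{m\geq0}K^{-m}\leq\frac{N_j}{2Mr_i}.$$
If $j=J+1$, it follows that $\sigma_i|t|\leq N_J+2Mr_J\sigma_J\leq(1+4M/c_0)N_J\leq N_{J+1}$.

(ii) On this set $|y_{j+1}|\geq|y_j|/(2K)\geq64$, so $q_{j+1}\geq4N_{j+1}$. If $j\geq1$, then $q_j\leq(3M)^aN_j\leq N_{j+1}$ by the choice of $K$ and $C_0$. Also $q_0\leq\Lambda(3MR)^a\leq N_1$, because $a<1-\gamma$. Now use (i).

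(iii) If $|x|\leq r_j$, then $\jb{y_j}^a\leq2$. If $|x|\geq r_j$, then by \eqref{eq:potter},
$$N_j\jb{y_j}^a\leq2C_0\tau\,\omega(r_j)(|x|/r_j)^a\leq4C_0\tau\,\omega(|x|)\leq\tfrac18\omega(|x|).$$

(iv) Let $\mu_j\coloneqq aN_jr_j^{-2}\jb{y_j}^{-1-\delta}$, and suppose first that $j\leq J$. On $\Omega_j$ we have $\jb{y_j}\leq2|x|/\rho_j$. Hence \eqref{eq:sizes} gives
$$\sigma_j\mu_j\geq C^{-1}r_j^{-1-2\gamma}\rho_j^{1+\delta}|x|^{-1-\delta}\geq C^{-1}r_j^{3\gamma}|x|^{-1-\delta},\qquad\sigma_j^2\mu_j\geq C^{-1}r_j^{2\gamma}|x|^{-1-\delta}.$$
So for large $R$, Lemma \ref{lem:tilted} applies on $\Omega_j$ and $V^S$ can be absorbed. By \eqref{eq:sizes} we also have $\sigma_j^2\mu_j\geq a/(r_j^2+|x|^2)$, and \eqref{eq:duality} gives $G_j$.

For $j=J+1$, take $F(s)=N_j\jb{s/r_j}^a$. Then $F'\leq N_j/r_j\leq c_0$. The function $sF'(s)$ is increasing, and at $s=\rho_j$ it is at least $C^{-1}r_j^{1-5\gamma}$. Thus Lemma \ref{lem:radial} applies on $\Omega_j$ with $\mu=\mu_j\geq a/(r_j^2+|x|^2)$, and we conclude in the same way.
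\end{proof}

\step{4}{Deforming $w$ into an element of $\Ns_V$.}
Fix a radial $\chi\in C_c^\infty(\{|y|<2\};[0,1])$ equal to $1$ on $|y|\leq1$. Set $\chi_j\coloneqq\chi(y_j/M)$ for $0\leq j\leq J$, and $\chi_{J+1}\coloneqq1$. For $1\leq j\leq J+1$ we have
$$\chi_j\chi_{j-1}=\chi_{j-1},\qquad|x|\geq r_j\ \text{ on }\operatorname{supp}(1-\chi_{j-1}),\qquad|x|\leq Cr_j^2\ \text{ on }\operatorname{supp}\chi_{j-1}.$$
Let $\beta_j\coloneqq\beta(|x|/\rho_j)$, where $\beta$ is smooth with values in $[0,1]$, zero on $[0,2]$ and one on $[3,\infty)$.

Let $X$ be the Hilbert space with norm $\|g\|_X\coloneqq\|e^{2\sigma|x|}g\|$. Suppose that $g\in X$, $Pv_0=g$ and $e^{-\psi_0}v_0\in L^2$. Define recursively
$$f_j\coloneqq(1-\chi_{j-1})g-[P,\chi_{j-1}]v_{j-1},\qquad v_j\coloneqq G_jf_j\qquad(1\leq j\leq J+1),$$
and set
\begin{equation}\label{eq:u}
u\coloneqq\chi_0v_0+\sum_{j=1}^{J+1}\chi_j\beta_jv_j .
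\end{equation}
Each $f_j$ is supported in $|x|\geq r_j$, where $\beta_j=1$, and
$$\chi_jf_j=(\chi_j-\chi_{j-1})g-[P,\chi_{j-1}]v_{j-1}.$$
Also $\chi_j=1$ on $\{|x|\leq3\rho_j\}$. Therefore $Pu$ telescopes:
\begin{equation}\label{eq:Pu}
Pu=g+h,\qquad h\coloneqq\sum_{j=1}^{J+1}[P,\beta_j]v_j .
\end{equation}

Put $n_0\coloneqq\|e^{-\psi_0}v_0\|+\|g\|_X$ and $n_j\coloneqq\||x|e^{-\psi_j}f_j\|$ for $j\geq1$. The gradients $\nabla\psi_j$ are uniformly bounded. So Lemma \ref{lem:chain}(iv) and \eqref{eq:elliptic} give
\begin{equation}\label{eq:vj}
\big\|e^{-\psi_j}(|v_j|+|\nabla v_j|)\big\|_{L^2(|x|\geq2\rho_j)}\leq Cn_j,
\end{equation}
and the same bound holds on all of $\R^d$ for $j=0$. On $|x|\geq r_j$ we have $|x|e^{-\psi_j}\leq|x|e^{\sigma|x|+3N_j}\leq e^{2\sigma|x|}$. Together with Lemma \ref{lem:chain}(ii), this yields
$$n_j\leq\|g\|_X+Cr_j^2e^{-2N_j}n_{j-1}\leq n_0+\tfrac12n_{j-1}.$$
Hence $n_j\leq2n_0$ for all $j$. On $\operatorname{supp}\nabla\beta_j$ we have $2\sigma|x|+\psi_j\leq9\sigma\rho_j-2N_j\leq-N_j$, because $\rho_j\leq r_j^{-\gamma}N_j$. Consequently,
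\begin{equation}\label{eq:h}
\|h\|_X\leq Cn_0\sum_{j\geq1}e^{-N_j}=o(1)\,n_0\qquad\text{as }R\to\infty .
\end{equation}

Now take $v_0\coloneqq w+G_0g$, with $w$ from \eqref{eq:cgo}. The error $h$ is linear in the pair $(v_0,g)$, and so it is affine in $g$. By \eqref{eq:G0} and \eqref{eq:h}, the map $g\mapsto-h$ is a contraction of $X$ for large $R$, and its fixed point satisfies $\|g\|_X\to0$ as $R\to\infty$. For this $g$, \eqref{eq:Pu} gives $Pu=0$. Outside a compact set $u=v_{J+1}$, and $\psi_{J+1}=O(\jb{x}^a)$ for fixed $R$. Therefore
$$u\in\Ns_V .$$
As $R\to\infty$, the numbers $n_j$ stay uniformly bounded. By \eqref{eq:G0} and \eqref{eq:elliptic}, we also have
\begin{equation}\label{eq:v0}
\|\sg e^{-\psi_0}(v_0-w)\|\to0 .
\end{equation}

\step{5}{$W=0$.}
Let $\theta,\tilde\theta\in\Sph^{d-2}$. Apply Steps 2--4 to $V_1$ and $\theta$, obtaining $w$, $v_j$ and $u\in\Ns_{V_1}$. Apply them also to $V_2(x',-t)$ and $\tilde\theta$, and reflect back in $t$. This gives $\tilde w$, $\tilde v_j$ and $\tilde u\in\Ns_{V_2}$, with weights $\tilde\psi_j=-\sigma_jt+q_j$. The cutoffs are even in $t$, so they are the same in both cases.

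By \eqref{eq:orth2}, $\int Wu\tilde u=0$. Expand both factors by \eqref{eq:u}, and consider a term with indices $(i,j)\neq(0,0)$. It is supported in $\operatorname{supp}\chi_i\cap\operatorname{supp}\chi_j\cap\{|x|\geq\rho_1\}$, where $\sg$ is bounded. Since $q_0\leq\frac18\omega(|x|)+C$, parts (i) and (iii) of Lemma \ref{lem:chain} show that on this set
$$\psi_i+\tilde\psi_j=(\sigma_i-\sigma_j)t+q_i+q_j\leq\tfrac14\omega(|x|)+C-N_{\max(i,j)} .$$
By \eqref{eq:vj} and the Cauchy--Schwarz inequality, the term is $O(e^{-N_{\max(i,j)}})$. The sum of all such terms tends to $0$ as $R\to\infty$, by \eqref{eq:sizes}. The remaining term is $\int W\chi_0^2v_0\tilde v_0$, which tends to $\int Ww\tilde w$ by \eqref{eq:v0} and dominated convergence. Thus, for every large $\sigma$,
$$\int W\big(e^{i\kappa\theta\cdot x'}+\mathsf r\big)\big(e^{i\kappa\tilde\theta\cdot x'}+\tilde{\mathsf r}\big)\,dx=0 .$$

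Fix $\xi'\in\R^{d-1}$. Since $d-1\geq2$, for large $\sigma$ we can choose $\theta,\tilde\theta$ with $\kappa(\theta+\tilde\theta)=-\xi'$. Letting $\sigma\to\infty$ and using \eqref{eq:remainder}, we obtain $\widehat W(\xi',0)=0$. The hypotheses are invariant under rotations, so $\widehat W$ vanishes on every hyperplane through the origin. Hence $W=0$. \qed

\section{Proof of Theorem \ref{th:molecule}}
Let $\nu$ be a molecule. Its multipoles are the spherical harmonics
$$\mathcal Y_k(\theta)\coloneqq\int|y|^kP_k\Big(\theta\cdot\frac{y}{|y|}\Big)\,d\nu(y),$$
where $P_k$ is the Legendre polynomial. With $x=r\theta$, we have
\begin{equation}\label{eq:multipole}
V_\nu(x)-\sum_{k<n}\frac{\mathcal Y_k(\theta)}{r^{k+1}}=\int\bigg(\frac1{|x-y|}-\sum_{k<n}\frac{|y|^k}{r^{k+1}}P_k\Big(\theta\cdot\frac y{|y|}\Big)\bigg)d\nu(y).
\end{equation}
Recall that $|P_k|\leq1$ on $[-1,1]$. For $r\geq1$, the integrand is therefore bounded by $2|y|^nr^{-n-1}$ on $|y|\leq r/2$, and by $|x-y|^{-1}+n(2|y|/r)^n$ on $|y|\geq r/2$. It follows that \eqref{eq:multipole} is $O(r^{-n-1})$ at infinity for each fixed $n$. In particular, $V_\nu$ is admissible, with $V^L=-2\lambda/|x|$ near infinity and $-2\lambda=\nu(\R^3)$.

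Now suppose that $V_{\nu_1}$ and $V_{\nu_2}$ have the same scattering matrix, and let $\nu\coloneqq\nu_1-\nu_2$. By Proposition \ref{prop:multipole} below, the two potentials satisfy \eqref{eq:same} and all multipoles of $\nu$ vanish. So the left side of \eqref{eq:multipole} equals $V_\nu(x)$ for every $n$.

For large $r$, put $m\coloneqq\omega(r/2)\geq\frac12\omega(r)$ and take $n\coloneqq\lfloor m/8\rfloor$. The region $|y|\leq r/2$ contains all the point charges and contributes $O(2^{-n})$. In the region $s\coloneqq2|y|/r\geq1$, \eqref{eq:potter} gives $\omega(|y|)\geq\frac12m\sqrt s$. Hence
$$s^n\leq e^{2n\sqrt s}\leq e^{\omega(|y|)/2},\qquad e^{-\omega(|y|)/4}\leq e^{-m/8}.$$
This region therefore contributes at most
$$Ce^{-m/8}\int\big(|x-y|^{-1}+n\big)e^{-\omega(|y|)/4}dy\leq C(1+m)e^{-m/8}.$$
Thus $V_{\nu_1}-V_{\nu_2}=O(e^{-c\omega(|x|)})$ for some $c>0$. Since $c\omega$ is again a quasi-analytic rate, Theorem \ref{th:main} gives $V_\nu=0$. Finally, $\nu=-\frac1{4\pi}\Delta V_\nu=0$. \qed

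\section{Appendix: Recovering the Multipoles}

\begin{prop}\label{prop:multipole}
If $V_{\nu_1}$ and $V_{\nu_2}$ have the same scattering matrix, then they satisfy \eqref{eq:same}, and $\nu_1$ and $\nu_2$ have the same multipoles.
\end{prop}

The proof tests the scattering matrix on Coulomb waves of high angular momentum. Let $V=V_\nu$ and $-2\lambda=\nu(\R^3)$, and count the origin among the points $x_k$ in $\sg$. Let $\varphi_n$ be the regular Coulomb wave function $F_n(-\lambda,\cdot)$ of \cite[Chapter 33]{DLMF}. It has amplitude $1$ at infinity and solves
\begin{equation}\label{eq:radialODE}
\varphi_n''+\Big(1+\frac{2\lambda}r-\frac{n(n+1)}{r^2}\Big)\varphi_n=0 .
\end{equation}
Let $Y_n$ be the $L^2$-normalized positive multiple of $(\theta_1+i\theta_2)^n$, and set $u_n^0\coloneqq r^{-1}\varphi_n(r)Y_n(\theta)$. By (S3) for the Coulomb potential, the $u_n^0$ are bounded in $B^*$. Put $s_0\coloneqq\frac58$.

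\begin{lem}\label{lem:born}
For each $s\geq s_0$ there are $u_n\in\Hs_V$ such that, as $n\to\infty$,
$$\|\sg u_n^0\|_{-s}=O(n^{s_0-s}),\qquad\|\sg(u_n-u_n^0)\|_{-s}=O(n^{s_0-s-3/4}).$$
\end{lem}
\begin{proof}
Let $P^C\coloneqq-\Delta-2\lambda/|x|-1$, with outgoing resolvent $R_+^C$. Suppose that $u,P^Cu\in L^2_{-p}$, and that $u$ contains only spherical harmonics of degree at least $n/2$. Pair $P^Cu$ with $\jb{x}^{-2p}u$, and use Hardy's inequality and the angular part of the gradient. This gives
\begin{equation}\label{eq:barrier}
\|\sg u\|_{-p}+n\|u\|_{-p-1}\leq C\|\jb{x}^{-p}u\|_{H^1}\leq C_p\big(\|u\|_{-p}+\|P^Cu\|_{-p}\big).
\end{equation}
Fix a large integer $L$, and a smooth nondecreasing $\beta(r)$ which is zero near $0$ and one near infinity. By \eqref{eq:multipole},
$$V+\frac{2\lambda}{r}=Q+Q',\qquad Q\coloneqq\beta(r)\sum_{k=1}^L\frac{\mathcal Y_k(\theta)}{r^{k+1}}=O(\jb{x}^{-2}),\qquad|Q'|\leq C\sg\jb{x}^{-L-2}.$$
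For $1\leq i\leq L$, let $u_n^i\coloneqq-R_+^C(Qu_n^{i-1})$. These functions contain only degrees at least $n-L^2$. We claim that
\begin{equation}\label{eq:born}
\|\sg u_n^i\|_{-p}=O(n^{s_0-p-3i/4})\qquad\text{for all }p\geq s_0,\ 0\leq i\leq L .
\end{equation}
For $i=0$, iterate \eqref{eq:barrier} starting from $p=s_0$, and interpolate. For $i\geq1$, (S1) and the induction hypothesis give
$$\|u_n^i\|_{-s_0}\leq C\|u_n^{i-1}\|_{s_0-2}=O(n^{-3i/4}),\qquad\|P^Cu_n^i\|_{-p}=O(n^{s_0-p-3i/4}),$$
and the same iteration applies. This proves \eqref{eq:born}.

Let $U_n\coloneqq\sum_{i=0}^Lu_n^i$. By \eqref{eq:born}, $PU_n=Qu_n^L+Q'U_n$ is $O(n^{-3L/4})$ in $L^2_{s_0}$. By (S1) and \eqref{eq:elliptic}, $u_n\coloneqq U_n-R_+PU_n$ has the required property once $L$ is large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:multipole}]
We first recover the total charge. Let $f_n\coloneqq(V+2\lambda/r)u_n^0$. Lemma \ref{lem:born} gives $\|f_n\|_{s_0}=O(n^{-3/4})$. Applying (S3) to $u_n^0-R_+f_n\in\Hs_V$, and using \eqref{eq:coulombS} and Stirling's formula, we get
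$$\|S_VY_n-n^{-2\lambda i}Y_n\|\to0 .$$
So the two molecules satisfy $n^{2(\lambda_1-\lambda_2)i}\to1$, which forces $\lambda_1=\lambda_2$. The phases $\Phi$ then agree, and \eqref{eq:same} follows from (S3). By Lemma \ref{lem:green}, $W\coloneqq V_{\nu_1}-V_{\nu_2}$ satisfies \eqref{eq:orth}.

Suppose that $\nu_1-\nu_2$ has a first nonzero multipole $\mathcal Y$, of degree $\ell\geq1$. Then
$$W=\beta(r)r^{-1-\ell}\mathcal Y(\theta)+O(\sg\jb{x}^{-2-\ell}).$$
Let $k\in\{0,1\}$ have the parity of $\ell$. Apply Lemma \ref{lem:born} with $s=\frac{1+\ell}2$, to $V_{\nu_1}$ with index $n$ and to $V_{\nu_2}$ with index $n+k$. Insert the first solution and the complex conjugate of the second into \eqref{eq:orth}. The estimates of the lemma give
\begin{equation}\label{eq:product}
I_n\int_{\Sph^2}\mathcal Y\,Y_n\overline{Y_{n+k}}\,d\theta=O(n^{-\ell-1/2}),\qquad I_n\coloneqq\int_0^\infty\beta r^{-1-\ell}\varphi_n\varphi_{n+k}\,dr .
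\end{equation}

We show that $I_n\geq cn^{-\ell}$. For large $n$ and $r\geq2n$, the coefficient in \eqref{eq:radialODE} lies in $[\frac12,\frac32]$ and has bounded total variation. Gronwall's inequality shows that $\varphi_n^2+(\varphi_n')^2$ is comparable to $1$ there. As $|\varphi_n''|\leq\frac32|\varphi_n|$, it follows that $\int_{2n}^{3n}\varphi_n^2\geq cn$. This settles the case $k=0$. For $k=1$ we use the recurrence \cite[\S33.4]{DLMF}
$$\Big(1+\frac{\lambda^2}{(n+1)^2}\Big)^{1/2}\varphi_{n+1}=\Big(\frac{n+1}r-\frac\lambda{n+1}\Big)\varphi_n-\varphi_n' .$$
Integrating by parts and using $\beta'\geq0$, we get
$$\Big(1+\frac{\lambda^2}{(n+1)^2}\Big)^{1/2}I_n\geq\Big(n+\frac{1-\ell}2\Big)\int\beta r^{-2-\ell}\varphi_n^2\,dr-\frac{|\lambda|}{n+1}\int\beta r^{-1-\ell}\varphi_n^2\,dr .$$
The first term on the right is at least $cn^{-\ell}$, and the second is $O(n^{-\ell-3/4})$ by Lemma \ref{lem:born}.

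Thus the angular integral in \eqref{eq:product} tends to $0$. The functions $Y_n$ concentrate on the equator, so this says that
$$\int_0^{2\pi}\mathcal Y(\cos\phi,\sin\phi,0)e^{-ik\phi}\,d\phi=0 .$$
The coordinates were arbitrary, so the same holds for every rotation of $\mathcal Y$. By irreducibility it holds for every spherical harmonic of degree $\ell$. This is false for $P_\ell^k(\theta_3)e^{ik\phi}$, since $P_\ell^k(0)\neq0$ when $\ell-k$ is even. Hence all multipoles of $\nu_1-\nu_2$ vanish.
\end{proof}

\end{document}
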